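\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}\newcommand{\cM}{\mathcal M}
\newcommand{\bb}{\mathbf b}\newcommand{\bK}{\mathbf K}\newcommand{\rn}{\mathrm n}\newcommand{\ra}{\mathrm a}
\newcommand{\lle}{\preccurlyeq}\newcommand{\gge}{\succcurlyeq}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\im}{Im}

\begin{document}
\title{A wider range of hybrid level subconvexity for $GL(3)\times GL(2)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
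Let $F$ and $f$ be cuspidal newforms on $GL(3)$ and $GL(2)$ of distinct prime levels $P_1$ and $P_2$. We prove an explicit subconvex bound for $L(1/2,F\times f)$ whenever $P_2^{\varepsilon}<P_1<P_2^{3-\varepsilon}$. The range obtained by Kumar, Munshi and Singh was $P_2^{1/2+\varepsilon}<P_1<P_2^{3/2-\varepsilon}$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the central value of a $GL(3)\times GL(2)$ Rankin--Selberg $L$-function when both forms have large prime level. The conductor is $\cQ=P_1^2P_2^3$, and convexity gives $\cQ^{1/4+\varepsilon}$. Using the delta symbol, Kumar, Munshi and Singh \cite{KMS} proved
\begin{equation}\label{old}
L(1/2,F\times f)\ll \cQ^{1/4+\varepsilon}\big(P_1^{1/4}P_2^{-3/8}+P_1^{-1/4}P_2^{1/8}\big).
\end{equation}
This saves a power when $\log P_1/\log P_2$ lies in $(1/2,3/2)$. We enlarge this interval to $(0,3)$.

\begin{theorem}\label{T1}
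Let $P_1\ne P_2$ be primes. Suppose that $F$ is a $GL(3)$ Hecke--Maass cuspidal newform of level $P_1$, that $f$ is a holomorphic or Maass cuspidal newform of level $P_2$, and that both have trivial nebentypus. Then
\[
L(1/2,F\times f)\ll \cQ^{1/4+\varepsilon}\left(\frac1{P_1^{1/2}}+\frac1{P_2^{1/28}}+\frac{P_1^{1/4}}{P_2^{3/4}}\right).
\]
The implied constant depends only on $\varepsilon$ and on a bound for the archimedean parameters of $F$ and $f$.
\end{theorem}

So we have subconvexity for
\[
P_2^{\varepsilon}<P_1<P_2^{3-\varepsilon}.
\]
Theorem \ref{T1} is a consequence of four sharper estimates. We write $A\lle B$ for $A\ll_\varepsilon\cQ^\varepsilon B$.

\begin{theorem}\label{T2}
Under the same hypotheses,
\begin{align}
L(1/2,F\times f)&\lle P_2^{3/4}+P_1^{1/2}P_2^{25/36}+P_1P_2^{1/2},\label{B1}\\
L(1/2,F\times f)&\lle P_1^{3/10}P_2^{4/5}\qquad\text{if }P_1\le P_2^{2/3},\label{B2}\\
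L(1/2,F\times f)&\lle P_1+P_2,\label{B3}\\
L(1/2,F\times f)&\lle P_1^{3/4}+P_1^{3/16}P_2^{9/8}.\label{B4}
\end{align}
\end{theorem}

The new ranges come from \eqref{B1}, \eqref{B2} and \eqref{B4}. For $P_1\le P_2^{1/9}$ we get $P_2^{3/4+\varepsilon}$, so the level of $F$ costs nothing. For $P_1\asymp P_2^2$ we get $\cQ^{1/4-1/28+\varepsilon}$. The bound \eqref{B3} is a by-product of the proof of \eqref{B4}, and it squares the saving in \eqref{old}.

One would like to have $\cQ^{1/4-\delta}$ for all pairs of levels. We do not prove this. Our bounds save nothing when $F$ is fixed or when $P_1\ge P_2^3$.

We recall some related work. Hou \cite{Hou} treats symmetric square lifts $F$ of level $q^2$ with $P_2^{13/64+\varepsilon}\le q\le P_2^{11/40-\varepsilon}$, using positivity of the central values. Khan \cite{Kh1} gave a conditional result for fixed self-dual $F$. In lower rank, the problem with two varying levels was studied by Holowinsky and Munshi \cite{HM} and Ye \cite{Ye} for $GL(2)\times GL(2)$. The $GL(2)\times GL(1)$ analogue of \eqref{B3} is due to Khan \cite{Kh2}.

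We work with periods, and several of our tools are borrowed. Thickening a period and applying Cauchy's inequality goes back to Bernstein and Reznikov \cite{BR} and Venkatesh \cite{Ve}. The count in Section \ref{count} is a form of the relative trace formula used by Nelson \cite{Ne}, Hu and Nelson \cite{HN}, Yang \cite{Ya}, and Jana and Nunes \cite{JN}. The use of an Eisenstein series to produce a power of an $L$-function is taken from \cite{Ne,Ya}. Our test vectors follow Booker, Krishnamurthy and Lee \cite{BKL}, and our amplifier resembles the mass transfer in \cite{Sh}. The Weyl element in Section \ref{horo} is the one through which Nunes \cite{Nu} explains the reciprocity law of Blomer and Khan \cite{BK}. The saving in Section \ref{freq} is related to the bounds of Dasgupta, Leung and Young \cite{DLY} for Kloosterman sums with varying modulus.

\section{The Set-up}

We use two pairs $(\Pi,\pi)$ of representations of $GL(n+1)\times GL(n)$, with conductors $R$ and $p$:
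\[
\begin{array}{lllll}
n=2:&\Pi=F,&\pi=f,&R=P_1,&p=P_2;\\
n=3:&\Pi=f\boxplus f,&\pi=F,&R=P_2^2,&p=P_1.
\end{array}
\]
In both cases $L(s,\Pi\times\pi)=\sum\lambda(k)k^{-s}$ equals $L(s,F\times f)^{n-1}$ and has conductor $C=R^np^{n+1}$.

We embed $GL(d-1)$ in the upper left corner of $GL(d)$, and put $u(x)=\left(\begin{smallmatrix}I&x\\0&1\end{smallmatrix}\right)$. The group $\bK=GL_n(\widehat\Z)$ has volume one. The groups $\Gamma_0(m)$ and $\bK_0(m)$ consist of the matrices with last row $\equiv(0,\dots,0,*)\bmod m$. The letter $D$ denotes a fixed left-invariant differential operator. Adelic quotients carry probability measures.

\subsection{Known results}
We shall use the following facts.

(A) The Satake parameters of $f$ and $F$ at a prime $\ell$ are at most $\ell^{7/64}$ and $\ell^{5/14}$ in size \cite{Kim}. For $\rho\in\{f,F\}$ one has $(s-1)L(s,\rho\times\tilde\rho)\lle|s|^2$ on $1\le\Re s\le2$ \cite{Li}. Hence the Dirichlet coefficients satisfy $\sum_{k\le x}(|\lambda(k)|+\lambda_f(k)^2)\lle x^{1+\varepsilon}$.

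(B) A local newvector on $GL_d(\Q_\ell)$ with $W(1)=1$ satisfies $W(\ell^\mu)=\Delta_d^{1/2}(\ell^\mu)s_\mu(\alpha)$ for $\mu_1\ge\dots\ge\mu_d=0$, and vanishes at the other $\mu$ with $\mu_d=0$. Here $\Delta_d$ is the modulus character, $s_\mu$ is the Schur polynomial, and $\alpha$ lists the inverse roots of the local $L$-factor (see \cite{Ma}).

(C) On a generic irreducible unitary representation of $GL_d(\Q_v)$, the $L^2$-norm $\|W\|$ of the restriction of $W$ to $GL_{d-1}$, modulo the unipotent group, is invariant \cite{Be,Ba}. Over $\R$, every smooth Whittaker-equivariant function on $GL_{d-1}(\R)$ of compact support modulo the unipotent group is such a restriction \cite{Ja}. The Lie algebra acts on these restrictions by differential operators depending polynomially on the infinitesimal character \cite[Part 3]{Ne}. So for a fixed restriction, $\|DW\|$ is polynomially bounded in the parameters.

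(D) Let $t>0$ and $\Pi_t=f|\cdot|^{it}\boxplus f|\cdot|^{-it}$. Suppose that an Eisenstein series in $\Pi_t$ has Whittaker function $\prod W_v$, with $W_v$ as in (B) outside $V=\{\infty,P_2\}$. Then its inducing section has norm
\[
\asymp \operatorname*{Res}_{s=1}L^V(s,f\times f)\cdot|L^V(1+2it,f\times f)|\prod_{v\in V}\|W_v\|.
\]
This is Shahidi's formula \cite{Sha} combined with the unitarity of the Jacquet integral \cite[Appendix A]{FLO}.

For a lattice $\Lambda\subset\R^d$, scaled to covolume one, let $\hgt(\Lambda)^{-1}$ be the length of the shortest nonzero vector in $\Lambda$ or its dual. We view $\hgt$ as a function on the adelic quotient of $PGL(d)$.

\begin{lemma}\label{RS}
Let $\phi$ lie in the representation of $GL_d(\A)$ generated by $F$ or $f$, and have principal level $q\le\cQ^{O(1)}$. Suppose its Whittaker function is $W_\infty W_q\prod_{\ell\nmid q}W_\ell$, with $W_\ell(1)=1$, $\|W_q\|\ll1$ and $\|DW_\infty\|\ll_D1$.
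\begin{enumerate}
\item If $\log X\ll\log\cQ$, the mean of $|\phi(u(x)h)|^2$ over $x\in(\A/\Q)^{d-1}$ and $h\in GL_{d-1}(\Q)\backslash GL_{d-1}(\A)$ with $|\det h|=1/X$ is $\lle1$.
\item We have $\int|\phi|^2\hgt^d\lle1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Parseval, the integral of the mean in (1) against $X^{-\varepsilon}dX/X$ is a constant times $\prod_v\int|W_v(h)|^2|\det h|^\varepsilon dh$. The primes $\ell\nmid q$ contribute $\lle1$ by (A) and (B). On the support of $W_q$ we have $|\det h|\le q^{O(1)}$. At infinity, $|\det h|^\varepsilon$ is absorbed by derivatives. So the integral is $\lle1$, and Sobolev's inequality in $X$ gives (1).

Averaging over the maximal compact subgroup turns the same integral into the unfolding of $\int|\phi(g)|^2\sum_{\xi}|\xi g|^{-d(1+\varepsilon)}dg$, with $\xi$ primitive. Together with the same bound for $\phi({}^tg^{-1})$, this gives (2).
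\end{proof}

\subsection{Approximate functional equation}
Put $S_v(N)=\sum_k\lambda(k)k^{-1/2}v(k/N)$. By \cite[Theorem 5.3]{IK} there is a bounded set of smooth functions $v$ supported in $[1,2]$ such that
\begin{equation}\label{AFE}
L(1/2,F\times f)^{n-1}\lle1+\cS,\qquad \cS=\sup_{v}\sup_{N>0}|S_v(N)|.
\end{equation}
We may assume $\cS\ge1$. Fix $v$ and $N$ with $|S_v(N)|\ge\cS/2$. The trivial bound and the functional equation give $S_v(N)\lle\min(N,C/N)^{1/2}$. Hence
\begin{equation}\label{Nrange}
\cS^2\lle N\lle C/\cS^2.
\end{equation}

\subsection{Periods}
Let $\phi\in\pi$ have $\bar\psi$-Whittaker function $W'$, where $\psi$ is the standard additive character. We take $W'$ to be the normalized newvector at the finite places. At infinity it is given by a fixed restriction as in (C), with $W'_\infty(1)=1$. Its derivatives near $1$ are bounded. So there is a fixed $\psi$-equivariant bump function $W_0$ on $SL_n(\R)$ with $|\int W_0W'_\infty|\asymp1$.

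Let $W$ be the $\psi$-Whittaker function of $\Pi$ which is the normalized newvector at the finite places, and for which
\[
W_\infty(h)=v(\det h)\,W_0\big(h/(\det h)^{1/n}\big),\qquad h\in GL_n(\R).
\]
For $n=2$ let $\varphi$ be the corresponding cusp form.

For $n=3$ define $W^t$ in $\Pi_t$ by the same recipe, and let $E_t$ be the corresponding Eisenstein series. Fix an even Schwartz function $h_0$ with $h_0(0)=0$ and $\int_0^\infty h_0(t)\cos(tx)\,dt=1$ for $|x|\le1$. Put
\[
\varphi=\int_0^\infty Z h_0(Z t)E_t\,dt,\qquad Z=20\log\cQ.
\]
By (B), the finite part of $W^t(h)$ is an even trigonometric polynomial in $t$, with frequencies at most $-\log|\det h|_{\rm fin}$. So the Whittaker function of $\varphi$ equals $W$ at every $h\in GL_3(\A)$ with $|\det h|\ge\cQ^{-10}$.

In both cases
\begin{equation}\label{L2}
\|D\varphi\|_2\lle1.
\end{equation}
For $n=2$ this is Lemma \ref{RS}. For $n=3$ it follows from the Plancherel formula and (A), (C), (D), since the zero of $h_0$ cancels the pole at $t=0$.

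We use the modulus $m=p$, with $\phi_p=\phi$. For $n=3$ we also use $m=p\ell$, where $\ell\nmid P_1P_2$ is prime and $\ell\ll\cQ$. In that case we translate $\phi$ by $\diag(\ell^{-1},\ell^{-1},1)\in GL_3(\Q_\ell)$, subtract the spherical component $\kappa_\ell\phi$ of the translate, and call the result $\phi_m$. By (A), $\kappa_\ell\ll\ell^{-9/14}$. In all cases $\phi_m$ is fixed by $\bK_0(m)$. With $c_m$ the Ramanujan sum, define
\[
\cP_m(X)=m^{-n}\sum_{\bb\in(\Z/m)^n}c_m(b_n)\int_{|\det h|=1/X}\varphi\big(h\,u(\bb/m)_{\rm fin}\big)\phi_m(h)\,dh,
\]
where $h$ runs over $GL_n(\Q)\backslash GL_n(\A)$.

\begin{lemma}\label{period}
We have $\cS\ll p^{n-1}|\cP_p(N)|$. If $n=3$ and $\ell$ is large enough, then also $\cS\ll(p\ell)^2|\cP_{p\ell}(N\ell^2)|$.
\end{lemma}

\begin{proof}
The integral unfolds to a Whittaker integral in the usual way. For $n=3$ the degenerate Fourier terms of $\varphi$ do not contribute, because $\phi_m$ is cuspidal (cf.\ \cite{IY}). The last row of $h_{\rm fin}$ is integral on the support of $W$, and the sum over $\bb$ restricts it to be $\equiv(0,\dots,0,\text{unit})\bmod m$.

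By (B) and Cauchy's identity, the local zeta integral at a prime not dividing $m$ is the local factor of $L(1/2+s,\Pi\times\pi)$. At $p$ it is this factor times $\vol\bK_0(p)$. So $|\cP_p(N)|\asymp p^{1-n}|S_v(N)|$.

Now let $m=p\ell$, and let $\alpha,\beta$ be the Satake parameters of $\Pi,\pi$ at $\ell$. The integral at $\ell$ is $\vol\bK_0(\ell)$ times
\[
\sum_{\mu_1\ge\mu_2\ge0}\big(\ell^{-2s}s_{\mu+(1,1)}(\alpha)-\kappa_\ell s_\mu(\alpha)\big)s_\mu(\beta)\ell^{-(\mu_1+\mu_2)(1/2+s)}.
\]
Put $A=s_{(1,1)}(\alpha)=\lambda_f(\ell)^2+2$, so that $A\ge\max(2,|\alpha_i|^2)$. Note that $\frac12-\frac7{64}-\frac5{14}>\frac1{30}$. So after division by the local $L$-factor, the sum is $A\ell^{-2s}+\sum_jz_j\ell^{-js}$ with $\sum|z_j|\ll A\ell^{-1/30}$. Therefore
\[
m^2|\cP_m(N\ell^2)|\asymp\Big|AS_v(N)+\sum_jz_jS_v(N\ell^{2-j})\Big|\ge A\cS\big(\tfrac12-O(\ell^{-1/30})\big).\qedhere
\]
\end{proof}

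\subsection{Ideas behind the proof}
This subsection is only a sketch. The period is an integral over an orbit of volume $p^n$ in a space of volume $R^n$. A count shows that the orbit overlaps itself no more than it must, so $\cS^2\lle R^n+p^n$. For $n=2$ this is subconvex in the range of \cite{KMS}. For $n=3$ the two forms have exchanged roles, and the range becomes $P_2^{3/2}<P_1<P_2^3$. The average over $\ell$ makes the two ranges overlap.

For small $P_1$ we take $n=2$ and need cancellation in the period. We reduce it to a sum over the points $t/p$ of a closed horocycle of level $R$. Poisson summation gives the frequencies $ps$, and Selberg's identity moves $s$ onto the coefficients of $F$. After Cauchy's inequality we meet twisted Kloosterman sums $S_\chi(p,p;c)$ with $c\lle p$. Weil's bound gives the convexity exponent in $p$, while the condition $R\mid c$ removes the dependence on $R$. This works for $R<p^{1/2}$. Near $R=p^{1/2}$ we omit Poisson summation and use a fourth moment.

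\section{Counting lattice points}\label{count}

\begin{lemma}\label{GN}
Let $\Lambda\subset\R^n$ be a lattice, with $n\in\{2,3\}$. Let $\nu$ count its nonzero points in a centred ball of volume $O(E\operatorname{covol}\Lambda)$. Then $\nu\ll E\hgt(\Lambda)^n$ and $\nu^2\ll(E+E^2)\hgt(\Lambda)^n$.
\end{lemma}

\begin{proof}
Scale to covolume one. As $n\le3$, each product of the first $j$ successive minima is $\gg\hgt(\Lambda)^{-1}$. So $\nu\ll\hgt(\Lambda)\max(E,E^{1/n})$. Also $\nu=0$ unless $\hgt(\Lambda)E^{1/n}\gg1$. Both claims follow.
\end{proof}

\begin{lemma}\label{geom}
Let $\cM$ be a set of moduli $m\asymp M$ as above. Let $X_m\asymp X$, where $R^n\lle X\lle M^{n+1}$. Then
\[
\sum_{m\in\cM}m^{n-1}|\cP_m(X_m)|\lle|\cM|^{1/2}R^{n/2}+|\cM|M^{n/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the classical form.} Integrating over $\bK$ first, we find that $\cP_m(X_m)$ is a constant times
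\[
\int m^{-n}\sum_{\bb\bmod m}\varphi(u(\bb/m)h)\phi_{m,\bb}(h)\,dh,\qquad \phi_{m,\bb}=\int_\bK c_m\big((k^{-1}\bb)_n\big)\,k\phi_m\,dk.
\]
Here $h\in GL_n(\Z)\backslash GL_n(\R)$ and $|\det h|=1/X_m$. We have $k\phi_{m,\bb}=\phi_{m,k\bb}$, and $\phi_{m,t\bb}=\phi_{m,\bb}$ for $t\in(\Z/m)^\times$. The vector $\phi_m$ has no spherical component at any prime dividing $m$, so $\phi_{m,\bb}=0$ unless $\bb$ is primitive modulo $m$. Opening the Ramanujan sum gives
\[
\phi_{m,\bb}=\vol\bK_0(m)\sum_{\xi\bmod m\text{ primitive}}e(\xi\bb/m)\,k_\xi\phi_m
\]
for suitable $k_\xi\in\bK$. By Parseval in $\bb$, $\|\phi_{m,\bb}\|\ll m^{1-n/2}\|\phi\|$.

Let $\mathcal Y_m$ be the space of pairs $(\bb,h)$ modulo $GL_n(\Z)$, with $\bb$ primitive and with the measure $m^{-n}dh$. Put $\mathcal Y=\bigsqcup\mathcal Y_m$. For $\omega=(\bb,h)$ put
\[
g_\omega=u(\bb/m)h,\qquad w(\omega)=m^{n/2-1}|\phi_{m,\bb}(h)|.
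\]
The sum in the lemma is $\ll M^{n/2}I$, where $I=\int_{\mathcal Y}|\varphi(g_\omega)|w(\omega)\,d\omega$.

\emph{Step 2: Cauchy's inequality.} By Sobolev's inequality, $|\varphi(g)|$ is bounded by the integral of finitely many $|D\varphi|$ over $gU$, for a fixed compact neighbourhood $U$ of $1$. Insert this in $I$, and apply Cauchy's inequality on the part of $\Gamma_0(R)\backslash GL_{n+1}(\R)$ with $|\det|\asymp1/X$. This part has volume $\asymp R^n$. Using \eqref{L2} and $2ww'\le w^2+w'^2$, we get
\[
I^2\lle R^n\int_{\mathcal Y}w(\omega)^2\int_{\mathcal Y}\#\{\gamma\in\Gamma_0(R):g_\omega^{-1}\gamma g_{\omega'}\in UU^{-1}\}\,d\omega'\,d\omega.
\]
On $\mathcal Y_{m'}$ we may fix $\bb'$ and take $h'$ modulo the stabilizer of $\bb'$. That group corresponds to the stabilizer in $\Gamma_0(R)$ of the column ${}^t(\bb',m')$ and the row $(0,1)$. After unfolding, the inner integral is therefore $\ll M^{-n}\mathcal N(\omega)$. Here $\mathcal N(\omega)$ counts the primitive integral columns $\mathbf x={}^t(x,r_1)$ and rows $\mathbf y=(Ry,y_0)$, with $x,y\in\Z^n$, such that
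\[
\mathbf y\mathbf x=m'\in\cM,\qquad g_\omega^{-1}\mathbf x\ll M,\qquad \mathbf yg_\omega\ll1.
\]

\emph{Step 3: the count.} Put $\xi=mx-r_1\bb$ and $r_2=Ry\bb+my_0$. The conditions give
\[
h^{-1}\xi\ll M^2,\qquad yh\ll1/R,\qquad r_1,r_2\ll M,\qquad r_1r_2=mm'-Ry\xi.
\]
The last number is nonzero since $R\nmid mm'$. So $(\xi,y,m')$ leaves $\lle1$ choices for $(r_1,r_2)$. By primitivity, only $O(1)$ pairs have $\xi=0$ and $y=0$.

Let $d=(r_1,r_2,m)$. Then $h^{-1}\xi$ and $yh$ lie in the lattices
\[
\Lambda_1=h^{-1}(\Z d\bb+m\Z^n),\qquad\Lambda_2=\{y\in\Z^n:d\mid y\bb\}h.
\]
Let $\nu_1,\nu_2$ count their nonzero points in the above balls. Lemma \ref{GN} applies with $E=E_i/d$, where $E_1=M^{n+1}/X\gge1$ and $E_2=X/R^n\gge1$.

Now replace $\bb$ by $t\bb$, with $t\in(\Z/m)^\times$. This preserves the measure, the weight $w$ and both lattices. The congruences $\xi\equiv-r_1t\bb$ and $r_2\equiv Rty\bb\pmod m$ determine $t$ modulo $m/d$. So the average of $\mathcal N$ over $t$ is
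\[
\lle1+|\cM|\sum_{d\mid m}\frac dM(\nu_1\nu_2+\nu_1+\nu_2).
\]
Each $\Lambda_i$ is the lattice attached to an $m$-adic translate of the point $\omega$. Lemma \ref{RS}(2), applied to a translate of $m^{n/2-1}\phi_{m,\bb}$, thus gives $\int_{\mathcal Y_m}w^2\hgt(\Lambda_i)^n\lle1$. Hence $\int w^2\nu_i\lle E_i/d$ and $\int w^2\nu_i^2\lle E_i^2/d$. By Cauchy's inequality,
\[
\int_{\mathcal Y_m}w^2\mathcal N\lle1+|\cM|E_1E_2/M=1+|\cM|M^n/R^n.
\]
So $I^2\lle|\cM|R^nM^{-n}+|\cM|^2$, as required.
\end{proof}

\begin{proof}[Proof of \eqref{B3} and \eqref{B4}]
Let $n=2$. If $\cS>R$, then \eqref{Nrange} allows $\cM=\{p\}$ and $X=N$ in Lemma \ref{geom}. With Lemma \ref{period} we get $\cS\lle R+p$, which is \eqref{B3}.

Let $n=3$. Take $\cM=\{p\ell:L\le\ell\le2L\}$, where $L$ is a large constant times $1+(R/p)^{3/4}$. If $\cS^2>R^3/L$, then \eqref{Nrange} gives $R^3\lle NL^2\lle(pL)^4$. So the two lemmas apply with $X_{p\ell}=N\ell^2$. In either case
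\[
\cS^2\lle R^3/L+(pL)^3\ll P_1^3+P_1^{3/4}P_2^{9/2}.
\]
By \eqref{AFE} this bounds $|L(1/2,F\times f)|^4$, and \eqref{B4} follows.
\end{proof}

\section{Passing to a horocycle}\label{horo}

From now on $\Pi=F$, $\pi=f$, $R=P_1$ and $p=P_2$, and the letters $n,m,M$ are free for other uses. Let $G=SL_2(\R)$, $\rn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\ra(y)=\diag(y^{1/2},y^{-1/2})$. Quotients of $G$ carry a fixed Haar measure, and $\im g$ means $\im(gi)$.

\begin{lemma}\label{sup}
We have $\|D\varphi\|_\infty\lle R^{3/2}$.
\end{lemma}

\begin{proof}
Let $g$ lie in a Siegel set, with coordinates $y_1,y_2\gg1$ and $y=\max(y_1,y_2)$. Let $k\in GL_3(\widehat\Z)$. A bounded neighbourhood of $g$ covers each point of the level one quotient $O(y_1^2y_2^2)$ times, and $\hgt^3\asymp y_1y_2y$ on it. Since $\bK_0(R)$ has index $\asymp R^2$, Sobolev's inequality and Lemma \ref{RS}(2) give $|D\varphi(gk)|^2\lle R^2y$.

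The function $D\varphi(\cdot\,k)$ has mean zero and periods $R$ along the unipotent radical belonging to $y$. So the mean value theorem improves the bound for $|D\varphi(gk)|$ by a factor $\min(1,R/y)$.
\end{proof}

For $\kappa\in SO(2)$ and $y=1/M$ write $\phi(\rn(x)\ra(y)\kappa)=\sum_{m}b(m)e(-mx)$. Then $b(0)=0$ and $b(m)\ll_A|\lambda_f(|m|)||m|^{-1/2}(1+|m|/M)^{-A}$. In particular $\sum|b(m)|^2\lle1$ and $\sum|b(m)|\lle M^{1/2}$. Put $z=N^{-1/2}$ and
\[
\Psi(h)=\frac1p\sum_{t\bmod p}\varphi\big(u({}^t(t/p,0))h\big),\qquad J=\int_0^1\Psi(z\rn(x)\ra(y)\kappa)\phi(\rn(x)\ra(y)\kappa)\,dx.
\]

\begin{lemma}\label{hor}
There are $\kappa$ and $1\lle M\lle p$ such that $\cS\lle M|J|+R^{3/2}$.
\end{lemma}

\begin{proof}
We have $c_p(b_2)=p\mathbf 1_{b_2=0}-1$. The term $-1$ gives a $\bK$-invariant function, which is orthogonal to $\pi$. So Lemma \ref{period} gives
\[
\cS\ll\Big|\int_{\Gamma_0(p)\backslash G}\Psi(zg)\phi(g)\,dg\Big|.
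\]
We insert a lattice version of the delta symbol of \cite{DFI}. The radial function $\Theta(r)=(2\pi r^2-1)e^{-\pi r^2}$ on $\R^2$ is the negative of its Fourier transform. So its sum over the nonzero points of any unimodular lattice is $1$. For the lattice $p^{-1/2}(p\Z\times\Z)g$ this reads
\[
1=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(p)}\big(\omega(p\im\gamma g)+\omega(\im\gamma w_pg)\big),\qquad\omega(y)=\sum_{j\ne0}\Theta(j/\sqrt y),
\]
where $w_p$ is the Fricke involution. Since $\int_\R\Theta=0$, we have $\omega(y)\ll_A\min(1,y^A)$.

Now unfold. The first term gives $\iint\omega(py)J\,y^{-2}dy\,d\kappa$, in which only $1\lle1/y\lle p$ matters. The second term is $\lle R^{3/2}$, by Lemma \ref{sup} and $\phi(w_pg)=\pm\phi(g)$.
\end{proof}

We fix this $M$ and $\kappa$. Let $\mathcal L=\Z\times R^{-1}\Z$. We call a family $\Phi=(\Phi_\xi)_{0\ne\xi\in\mathcal L}$ of smooth functions on $G$ \emph{admissible at height $Y$} if $\Phi_\xi(\gamma g)=\Phi_{\xi\gamma}(g)$ for $\gamma\in\Gamma_0(R)\subset G$, and if for all fixed $A$ and $D$
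\begin{equation}\label{adm}
\int_{\Gamma_0(R)\backslash G}\sum_\xi\Big(1+\frac{|\xi g|}{M\sqrt Y}\Big)^A|D\Phi_\xi(g)|^2dg\lle R.
\end{equation}
All our heights satisfy $\log Y\ll\log\cQ$. For such a family and a measure $\nu$ on $[0,1)$ put
\[
J(\Phi,\nu)=\int\sum_\xi b(\xi_1)\Phi_\xi(g_x)\,d\nu(x),\qquad g_x=\rn(x)\ra(Y).
\]
Let $\nu_*$ be the uniform probability measure on the points $t/p$, and let $d\nu_j=e(-jx)\,dx$.

\begin{lemma}\label{weyl}
We have $J=J(\Phi,\nu_*)$ for a family $\Phi$ admissible at height $Y_0=(NM)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\tau$ be the permutation matrix exchanging the last two coordinates, and put $\tilde\varphi(g)=\varphi(\tau g\tau\kappa)$. This function is invariant under $\Gamma_0(R)\subset G$ and under $u(\Z\times R\Z)$. So
\[
\tilde\varphi(u(x)h)=\sum_{0\ne\xi\in\mathcal L}\tilde\varphi_\xi(h)e(\xi x).
\]
Put $z'=1/(M\sqrt{Y_0})$. Conjugating by $\tau$ and dividing by a scalar, we find
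\[
\varphi\big(u({}^t(x',0))\,z\rn(x)\ra(y)\kappa\big)=\tilde\varphi\big(u({}^t(x,0))\,z'\rn(x')\ra(Y_0)\big).
\]
So the identity holds with $\Phi_\xi(g)=\tilde\varphi_\xi(z'g)$. Derivatives along $u$ multiply $\Phi_\xi(g)$ by the coordinates of $2\pi iz'\xi g$. Hence \eqref{adm} follows from Parseval and Lemma \ref{RS}(1), applied to a translate of $\varphi$, because $\Gamma_0(R)\backslash G$ has volume $\asymp R$.
\end{proof}

\section{Cauchy inequality}\label{cauchy}

Let $\Phi$ be admissible at height $Y$. Using a parametrix, we write $\Phi_\xi(g)$ as a fixed finite sum of terms $\int_GD\Phi_\xi(gg')\eta(g')\,dg'$, with $\eta$ real, continuous and compactly supported. Each term contributes to $J(\Phi,\nu)$ the amount
\[
\int_{\Gamma_0(R)\backslash G}\sum_\xi D\Phi_\xi(g)\int\sum_{\gamma\in\Gamma_0(R)}b\big((\xi\gamma^{-1})_1\big)\eta(g_x^{-1}\gamma g)\,d\nu(x)\,dg.
\]
Fix a function $\varpi(\zeta)\asymp(1+|\zeta|)^{-4}$ on $\R^2$ with compactly supported Fourier transform. We apply Cauchy's inequality with the weight $\varpi(\xi g/M\sqrt Y)$ and unfold. For one of the functions $\eta$ this gives
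\begin{equation}\label{CS}
|J(\Phi,\nu)|^2\lle R\,\Omega,
\end{equation}
where
\begin{align*}
\Omega&=\iint\sum_{\gamma\in\Gamma_0(R)}\int_G\eta(g)\eta(g_{x'}^{-1}\gamma g_xg)\,\mathcal B\,dg\,d\nu(x)\,d\bar\nu(x'),\\
\mathcal B&=\sum_\xi b(\xi_1)\overline{b\big((\xi\gamma^{-1})_1\big)}\,\varpi\Big(\frac{\xi g_xg}{M\sqrt Y}\Big).
\end{align*}
Write $\gamma=\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)$ with $c=Rk$.

\subsection{The terms $k=0$}
Call their contribution $\Omega_0$. Here $x'$ is within $O(Y)$ of $x$ modulo $1$, and
\[
\mathcal B\ll\sum_m|b(m)b(\pm m)|\sum_{\xi_2\in R^{-1}\Z}\Big(1+\frac{|mx+\xi_2|}{MY}\Big)^{-4}.
\]
The inner sum has integral $\ll RMY$ over $x\in[0,1)$. If $p\nmid m$, the numbers $mt/p+\xi_2$ cover $(pR)^{-1}\Z$ once. Also $\sum_{p\mid m}|b(m)|^2\lle1/p$. Therefore
\begin{equation}\label{diag}
\Omega_0\lle RMY^2\quad(\nu=\nu_j),\qquad\Omega_0\lle p^{-2}(1+pY)(1+pRMY)\quad(\nu=\nu_*).
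\end{equation}

\subsection{The terms $k\neq0$}
Put $r_1=cx+d$, $r_2=a-cx'$ and $K=1/(RY)$. Then
\[
g_{x'}^{-1}\gamma g_x=\begin{pmatrix}r_2&(r_1r_2-1)/(cY)\\cY&r_1\end{pmatrix}.
\]
This matrix is bounded. So we may split into dyadic ranges $|k|\sim K/T$ with $T\gg1$, and in such a range
\begin{equation}\label{supp}
r_1,r_2\ll1,\qquad r_1r_2=1+O(1/T).
\end{equation}
The pair $m_1=\xi_1$, $m_2=d\xi_1-c\xi_2$ runs over the integer solutions of $m_2\equiv dm_1\pmod k$, and
\[
\frac{\xi g_x}{M\sqrt Y}=\Big(\frac{m_1}M,\frac{r_1m_1-m_2}{McY}\Big).
\]
Put $\hat b(\theta)=\sum b(m)e(m\theta)$. We detect the congruence by additive characters and apply Fourier inversion to $\varpi$. This gives
\begin{equation}\label{Bform}
\mathcal B=\frac1{|k|}\sum_{q\mid k}\int\sigma_q(d;\theta)\,d\rho(\theta),\qquad\sigma_q(d;\theta)=\sideset{}{^*}\sum_{\alpha\bmod q}\hat b\Big(\theta_1+\frac{\alpha d}q\Big)\overline{\hat b\Big(\theta_2+\frac\alpha q\Big)}.
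\end{equation}
The measure $\rho$ depends only on $c,r_1,g$. It is the image of a bounded density of bounded support under
\[
(\upsilon_1,\upsilon_2)\longmapsto M^{-1}\big(\upsilon_1+r_1\upsilon_2/(cY),\ \upsilon_2/(cY)\big).
\]
By \eqref{supp}, either $T\ll1$ or $|r_1|\asymp1$. Hence $|\rho|$ is supported on $\theta_1,\theta_2\ll T/M$, it has density $\ll M^2/T$, and both of its marginals have density $\ll M/T$.

\section{Character sums}

Given $T$, define
\[
\mathcal D(q)=\frac MT\sideset{}{^*}\sum_{\alpha\bmod q}\int_{\theta\ll T/M}|\hat b(\alpha/q+\theta)|^2d\theta,\qquad\mathcal E(k)=\frac1{|k|}\sum_{q\mid k}\mathcal D(q).
\]
Then $\int|\sigma_q|\,d|\rho|\ll\mathcal D(q)$ and $\mathcal B\ll\mathcal E(k)$.

\begin{lemma}\label{second}
For $|k|\sim K/T$ we have $\mathcal E(k)\lle1+p/K$. For every integer $\delta\ge1$,
\[
\frac\delta Q\sum_{\substack{q\sim Q\\\delta\mid q}}\mathcal D(q)\lle Q+\frac{(\delta p)^{3/4}}{T^{1/4}},\qquad\sum_{\substack{|k|\sim K/T\\\delta\mid k}}\mathcal E(k)\lle\frac K{\delta T}+\frac{p^{3/4}}{(\delta T)^{1/4}}.
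\]
\end{lemma}

\begin{proof}
The arcs around the points $\alpha/k$ overlap $O(1+K/M)$ times, so Parseval gives the first claim. The fractions with $q\sim Q$ and $\delta\mid q$ are $\gg\delta/Q^2$ apart. In the same way we get $\sum\mathcal D(q)\lle Q^2/\delta+M/T$.

Next, $\hat b(\alpha/q+\theta)$ is a value of $\phi$ at a point which $SL_2(\Z)$ moves to height $y'\gg M/(qT)^2$. The Fourier expansion at either cusp of $\Gamma_0(p)$ bounds this value by $\lle(p/y')^{1/2}$. So we also have $\sum\mathcal D(q)\lle Q^4T^2p/(\delta M)$. The second claim now follows from $M\lle p$ and
\[
\min\Big(\frac{\delta M}{QT},\frac{Q^3T^2p}M\Big)\le\delta^{3/4}M^{1/2}p^{1/4}T^{-1/4}.
\]
The last sum in the lemma is
\[
\ll\sum_{q\ll K/T}\frac{\mathcal D(q)}{[q,\delta]}\le\frac1\delta\sum_{\delta'\mid\delta}\delta'\sum_{\substack{q\ll K/T\\\delta'\mid q}}\frac{\mathcal D(q)}q,
\]
and we apply the second claim to each $\delta'$.
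\end{proof}

\begin{lemma}\label{fourth}
Uniformly in $\theta$, we have $\sum_{q\sim Q}\sum^*_{d\bmod q}|\sigma_q(d;\theta)|^2\lle Q(Q+p)^2$.
\end{lemma}

\begin{proof}
By orthogonality of characters, the sum is
\[
\lle\frac1Q\max_i\sum_{q\sim Q}\sum_{\chi\bmod q}\Big|\sum_\alpha\chi(\alpha)\hat b(\theta_i+\alpha/q)\Big|^4.
\]
Let $\chi$ be induced by the primitive character $\chi^*$ modulo $q/\delta$. The formula for Gauss sums bounds the inner sum by
\[
(q/\delta)^{1/2}\sum_{d\mid\delta}d\,\Big|\sum_mb(dm)e(dm\theta_i)\bar\chi^*(m)\Big|.
\]
By (A), $\sum_m|b(dm)|^2\lle d^{-1+7/32}$. We apply the multiplicative large sieve \cite[Theorem 7.13]{IK} to the square of the sum over $m$. The total is
\[
\lle\frac1Q\sum_\delta\frac{Q^2}{\delta^2}\sum_{d\mid\delta}d^{2+7/16}\Big(\frac{Q^2}{\delta^2}+\frac{p^2}{d^2}\Big)\ll Q(Q+p)^2.\qedhere
\]
\end{proof}

Let $\delta_2$ be the part of $k$ composed of $p$ and $R$, and let $\delta_1$ be the cube-full part of $k/\delta_2$. Put $\mathfrak x(k)=\delta_1^{1/3}\delta_2^{1/2}$.

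\begin{lemma}\label{weil}
Let $j\mid(pR)^\infty$ and $c=Rk$. For every character $\chi$ modulo $c$,
\[
\sideset{}{^*}\sum_{d\bmod c}\chi(d)e\big(j(d+\bar d)/c\big)\lle(j,R)^{1/2}|c|^{1/2}\mathfrak x(k).
\]
\end{lemma}

\begin{proof}
Factor the sum over the prime powers $\ell^i\|c$. If $\ell\mid j$ we use the trivial bound. If $\ell\nmid j$ and $i=1$ we use Weil's bound.

Let $\ell\nmid j$ and $i\ge2$. Averaging over $d\mapsto d(1+\ell^{\lceil i/2\rceil}y)$ restricts $d$ to the roots of a monic quadratic modulo $\ell^{\lfloor i/2\rfloor}$. There are $O(\ell^{\lfloor i/4\rfloor})$ roots, so the local sum is $\ll\ell^{\lceil i/2\rceil+\lfloor i/4\rfloor}$. This is $\ell^{i/2}$ for $i=2$, and at most $\ell^{i/2+i/3}$ for $i\ge3$. For $\ell=R$ note that $i/3\le(i-1)/2$ when $i\ge3$.
\end{proof}

\section{Zero and non-zero frequencies}\label{freq}

In this section we prove \eqref{B1}. We may assume $\cS^2\ge R^2p$, so that $N\lle p^2$ by \eqref{Nrange}. We may also assume $R\le p$, since otherwise \eqref{B1} follows from convexity. For the family in Lemma \ref{weyl}, Poisson summation gives
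\begin{equation}\label{poisson}
J=\sum_{i\equiv0\bmod p}J(\Phi,\nu_i).
\end{equation}
By Lemma \ref{sup} and integration by parts, only $i\lle1/Y_0$ matters.

\subsection{Zero frequency}
\begin{lemma}\label{zero}
We have $M^2|J(\Phi,\nu_0)|^2\lle p^{3/2}$.
\end{lemma}

\begin{proof}
Write $\varphi(u(x)h)=\sum_{0\ne\xi\in\Z^2}\varphi_\xi(h)e(\xi x)$. Then $J(\Phi,\nu_0)$ is the integral $J$ with $\Psi$ replaced by $\sum_{r\ne0}\varphi_{(0,r)}$. By Cauchy's inequality,
\[
|J(\Phi,\nu_0)|^2\lle\sqrt{N/M}\int_0^1\sum_{r\ne0}\big(1+|r|\sqrt{M/N}\big)^2|\varphi_{(0,r)}(z\rn(x)\ra(y)\kappa)|^2dx.
\]
A unit neighbourhood of this horocycle has volume $\asymp M$ in $\rn(\Z)\backslash G$. So Sobolev's inequality and Lemma \ref{RS}(1) bound the integral by $\lle1/M$. The lemma follows from $\sqrt{NM}\lle p^{3/2}$.
\end{proof}

\subsection{Non-zero frequencies}
Write $i=js$, where $p\mid j\mid(pR)^\infty$, $s>0$ and $(s,pR)=1$. There are $\lle1$ choices for $j$ and for a dyadic range $s\sim S$.

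\begin{lemma}\label{selberg}
We have $\sum_{s\sim S}J(\Phi,\nu_{js})=J(\Phi^*,\nu_j)$ for a family $\Phi^*$ admissible at height $SY_0$.
\end{lemma}

\begin{proof}
The orbits of $\Gamma_0(R)$ on $\mathcal L\setminus\{0\}$ are represented by $(0,r/R)$ and $(r,0)$, with $r\ge1$. Put $\gamma_c=\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$ and
\[
\Phi_{r,1}=\Phi_{(0,r/R)},\qquad\Phi_{r,R}(g)=\Phi_{(r,0)}(\gamma_1^{-1}g).
\]
An equivariant family is the same thing as a collection of functions $\Phi_{r,w}$ on $\rn(w\Z)\backslash G$, with $w\in\{1,R\}$. The left side of \eqref{adm} unfolds to a sum of integrals over these quotients. Let $\Phi_{r,w}^{(n)}$ be the component on which $\rn(x)$ acts by $e(nx/w)$. It vanishes for $n=0$, because $\varphi$ is cuspidal.

The Bruhat decomposition gives
\[
J(\Phi,\nu_{js})=\sum_{w,r,n}\ \sum_{\substack{c\ne0\\(c,R)=R/w}}b\Big(\frac{rwc}R\Big)S(n\bar w,js;c)\int_\R\Phi^{(n)}_{r,w}\big(\gamma_c\rn(x)\ra(Y_0)\big)e(-jsx)\,dx.
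\]
Selberg's identity states that $S(m,n;c)=\sum_{d\mid(m,n,c)}dS(mn/d^2,1;c/d)$. Since $(s,j)=1$, it implies
\[
S(n\bar w,js;c)=\sum_{d\mid(n,s,c)}d\,S(ns\bar w/d^2,j;c/d).
\]
Substitute $x\mapsto x/s$, and use
\[
\gamma_c\rn(x/s)\ra(Y_0)=\ra(s/d^2)\gamma_{c/d}\rn(x)\ra(SY_0)\ra(s/S).
\]
Taking $rd$ and $c/d$ as the new $r$ and $c$, we obtain the required identity with
\[
\Phi^*_{r,w}(g)=\sum_{s\sim S}\ \sum_{d\mid(r,s)}\ \sum_{n\equiv0\bmod d}\frac ds\,\Phi^{(n)}_{r/d,w}\big(\ra(s/d^2)\,g\,\ra(s/S)\big).
\]

It remains to check \eqref{adm}. The right translation is bounded. The left translation turns the weight for height $Y_0$ into the weight for height $SY_0$, and it multiplies squared norms by $s/d^2$. So each term has squared norm $\ll1/s$ times that of $\Phi^{(n)}_{r/d,w}$.

A term has frequency $(n/d)(s/d)$. Hence, for fixed $r$, only $O(|rns|^\varepsilon)$ terms share its frequency. This factor is harmless. Indeed, for $\Phi^{(n)}_{r,w}$ the number $r^2|n|$ is at most $\cQ^{O(1)}$ times
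\[
\frac{|n|\im g}w\cdot\Big(\frac{rw}{RM\sqrt{Y_0\im g}}\Big)^2,
\]
and these two factors are absorbed by $D$ and by the weight in \eqref{adm}. Parseval and $\sum_{s\sim S}\sum_{d\mid s}1/s\lle1$ complete the proof.
\end{proof}

\begin{lemma}\label{nonzero}
If $\Phi^*$ is admissible at height $Y\lle1/|j|$, then
\[
M^2|J(\Phi^*,\nu_j)|^2\lle R^2p+p^{3/2}+Rp^{25/18}.
\]
\end{lemma}

\begin{proof}
Consider the terms of $\Omega$ with a given $c\ne0$. The sum over $\gamma$ and the integral over $x,x'$ unfold to a sum over $d\bmod c$ and an integral $c^{-2}dr_1dr_2$. The region \eqref{supp} has area $\ll1/T$. The phase is
\[
e(j(x'-x))=e\big(j(d+\bar d)/c\big)\,e\big(-j(r_1+r_2)/c\big).
\]
The only other dependence on $d$ is through $\sigma_q(d;\theta)$, which is a matrix coefficient of the abelian group $(\Z/c)^\times$. We expand it in characters and apply Lemma \ref{weil} and Parseval. Since $|c|\asymp1/(YT)$, the range $|k|\sim K/T$ contributes
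\[
\lle(j,R)^{1/2}Y^{3/2}T^{1/2}\sum_{|k|\sim K/T}\mathfrak x(k)\mathcal E(k).
\]
Restrict to $\mathfrak x(k)\sim X$. There are $O(V^{1/3})$ cube-full integers up to $V$. So the numbers $\delta=\delta_1\delta_2$ that occur satisfy $\sum\delta^{-1}\lle X^{-2}$ and $\sum\delta^{-1/4}\lle X^{1/4}$. The two bounds for $\mathcal E$ in Lemma \ref{second} give
\[
T^{1/2}\sum\mathfrak x(k)\mathcal E(k)\lle K+\min\big(X^{5/4}T^{1/4}p^{3/4},\ X^{-1}T^{-1/2}p\big)\ll K+p^{8/9}.
\]
In the last step we took a geometric mean with weights $4/9$ and $5/9$. With \eqref{diag} we get
\[
\Omega\lle RMY^2+(j,R)^{1/2}\big(Y^{1/2}/R+Y^{3/2}p^{8/9}\big).
\]
Now use \eqref{CS}, $M\lle p$ and $(j,R)Y\lle1/p$.
\end{proof}

Lemma \ref{hor}, \eqref{poisson} and Lemmas \ref{zero}--\ref{nonzero} give $\cS^2\lle p^{3/2}+Rp^{25/18}+R^2p$. This proves \eqref{B1}.

\section{The transition range}

We now prove \eqref{B2}. For $R<p^{1/4}$ it follows from convexity, so let $p^{1/4}\le R\le p^{2/3}$. We may assume $\cS^2\ge R^{3/5}p^{8/5}$. Then \eqref{Nrange} gives
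\begin{equation}\label{N2}
R^{3/5}p^{8/5}\lle N\lle(Rp)^{7/5}.
\end{equation}
We use Section \ref{cauchy} with $\nu=\nu_*$ and $Y=Y_0$. Put $H=p^2Y$, so that $H\gge1$ and $KH=p^2/R$.

\begin{lemma}\label{trans}
We have $p^2(\Omega-\Omega_0)\lle Hp^{3/4}+KH^{1/2}+H^{1/2}p^{5/4}R^{-1/4}$.
\end{lemma}

\begin{proof}
We must sum $\mathcal B$ over the triples $(\gamma,x,x')$ satisfying \eqref{supp}, where $x,x'\in p^{-1}\Z\cap[0,1)$.

Suppose first that $p\mid k$, so that $K\gg p$. Then $r_1,r_2$ are bounded integers. Together with $c$ and $x$ they determine the triple, because $ad\equiv1\pmod c$. So each $k$ has $O(p)$ triples. Since $\mathcal E(k)\lle1$, these $k$ contribute $\lle K$.

Now let $p\nmid k$. The triple is determined by $k$ and the integers $s_i=pr_i\ll p$. They satisfy
\[
s_1\equiv dp\pmod c,\qquad s_1s_2=p^2+ch,\qquad h\in\Z,\quad h\ll H.
\]
As $R\nmid p^2$, the product $s_1s_2$ is nonzero. So each $k$ has $\lle H$ triples.

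Insert \eqref{Bform}, and consider the ranges $|k|\sim K/T$ and $q\sim Q\ll K/T$. By Lemma \ref{second} they contribute
\begin{equation}\label{small}
\lle\frac HQ\sum_{q\sim Q}\mathcal D(q)\lle H(Q+p^{3/4}).
\end{equation}
This is enough for $Q\le p^{3/4}$. So let $Q>p^{3/4}$, in which case $|c|\ge RQ\ge p$.

Let $\mathcal N(q,d)$ count the triples with $q\mid k$ and with a given class $d\bmod q$. There are $O(K/TQ)$ choices for $k$ and $O(1+p/Q)$ choices for $s_1$. Then $s_2$ is determined modulo $c$, which leaves $O(1)$ choices. Also $\sum_{q,d}\mathcal N(q,d)\lle KH/T$. Hence
\[
\sum_{q,d}\mathcal N(q,d)^2\lle\frac{K^2H}{T^2Q}\Big(1+\frac pQ\Big).
\]
By the density bound for $\rho$, $|\int\sigma_q\,d\rho|^2$ is $\ll T$ times the mean of $|\sigma_q(d;\theta)|^2$ over the square $\theta_1,\theta_2\ll T/M$. Cauchy's inequality and Lemma \ref{fourth} now bound the contribution by
\[
\lle(TH)^{1/2}(Q+p)\Big(1+\frac pQ\Big)^{1/2}\ll(KH)^{1/2}\Big(Q^{1/2}+\frac{p^{3/2}}Q\Big)\ll KH^{1/2}+\frac{p^{5/2}}{R^{1/2}Q}.
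\]
Taking the smaller of this and \eqref{small} proves the lemma.
\end{proof}

We combine Lemmas \ref{hor} and \ref{trans} with \eqref{CS} and \eqref{diag}. Every term in the resulting bound for $M^2\Omega$ increases with $M$, so we may put $M=p$. Then $H=p^{3/2}N^{-1/2}$, and $p^2\Omega_0\lle RH\le Hp^{3/4}$. Thus
\[
\cS^2\lle R^3+Rp^{9/4}N^{-1/2}+p^{5/4}N^{1/4}+R^{3/4}p^2N^{-1/4}.
\]
By \eqref{N2} and $R\le p^{2/3}$, each term is $\lle R^{3/5}p^{8/5}$. This proves \eqref{B2}, and completes the proof of Theorem \ref{T2}.

\section{Conclusion}

Write $P_1=P_2^a$, and divide the bounds of Theorem \ref{T2} by $\cQ^{1/4}=P_1^{1/2}P_2^{3/4}$. The quotient is bounded as follows:
\[
\begin{array}{lll}
a\le3/7:&P_1^{-1/2}+P_2^{-1/18}+P_1^{1/2}P_2^{-1/4}\ll P_1^{-1/2}+P_2^{-1/28}&\text{by \eqref{B1}},\\[3pt]
3/7\le a\le2/3:&P_1^{-1/5}P_2^{1/20}\le P_2^{-1/28}&\text{by \eqref{B2}},\\[3pt]
2/3\le a\le7/5:&P_1^{1/2}P_2^{-3/4}+P_1^{-1/2}P_2^{1/4}\ll P_2^{-1/20}&\text{by \eqref{B3}},\\[3pt]
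a\ge7/5:&P_1^{1/4}P_2^{-3/4}+P_1^{-5/16}P_2^{3/8}\le P_1^{1/4}P_2^{-3/4}+P_2^{-1/16}&\text{by \eqref{B4}}.
\end{array}
\]
Theorem \ref{T1} follows.

\end{document}
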